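# Noetherianity and Krull dimension of generic representations over an arbitrary ring

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $R$ be any ring. We study finitely generated functors with noetherian values, from free $R$-modules of finite rank to a Grothendieck category. We prove that they are noetherian, and that they are built from polynomial functors and finite quotients of $R$. When their values have finite length, we compute their Krull dimension. This extends theorems of Djament and Touzé on commutative rings, and proves both parts of a conjecture of Djament, Touzé and Vespa. Over a finite field, it proves the strong artinian conjecture and Djament's conjectural description of the Krull filtration.

## Introduction

### Generic representations of general linear groups

Let $\mathbf P(R)$ be the category of free right modules of finite rank over a ring $R$. Functors from $\mathbf P(R)$ to modules over a ring $k$ are called *generic representations* of the groups $\mathrm{GL}_n(R)$, and form a category $\mathcal F(R,k)$. If $R$ is finite and $k$ is noetherian, this category is locally noetherian, by Putman–Sam [PS17] and Sam–Snowden [SS17]. For infinite $R$ this fails, and one restricts attention to functors with small values. Simple functors with finite-dimensional values were described in [DTV23]. Finitely generated ones are the subject of the memoir [DT24] by Djament and Touzé, where $R$ and $k$ are commutative.

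Here $R$ is **arbitrary**, and the target is **any Grothendieck category** $\mathcal E$. We write $\mathcal N$ for the category of finitely generated functors $\mathbf P(R)\to\mathcal E$ with noetherian values.

### The noetherian property

**Theorem 1** (Theorem 2.1). *Every functor in $\mathcal N$ is noetherian. More precisely, if $F$ is generated by $F(R^d)$ and $F(R^{d+1})$ is noetherian, then $F$ and all its values are noetherian.*

For $\mathcal E=k\text{-}\mathbf{Mod}$ with $R$ and $k$ commutative and $k$ noetherian, the first assertion is [DT24, Théorème 3]. That memoir also covers rings which are finite modules over a commutative subring. For vector spaces over a field and arbitrary $R$, the assertion is part (1) of [DTV23, Conjecture 11.11].

### Structure of functors with noetherian values

A functor has a *decomposition of type $FP$* if it has the form $X\mapsto B(X/X\mathfrak a,X)$, where $\mathfrak a$ is a two-sided ideal of finite index and $B$ is polynomial in its second variable.

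**Theorem 2** (Section 4). *Every $F\in\mathcal N$ has a finite filtration whose subquotients have decompositions of type $FP$. If the order of every finite quotient of $R$ acts invertibly on $F$, then $F$ itself has such a decomposition. If $R$ has no nonzero finite quotient, then $F$ is polynomial.*

The filtration cannot be avoided in general [DT24, §§11.3, C.3]. Its existence was left open in [DT24, §10.3], even for commutative local rings. The last two assertions extend [DT24, Théorèmes 12 and 11]. They apply to endofunctors of finite-dimensional vector spaces over any infinite division ring, a case which [DT24] singles out as unexplored.

To go further, we attach to $F\in\mathcal N$ finitely many finite $R$-modules, its *profile* $\mathcal T(F)$. Their maximal length is the *rank* of $F$. The functors of rank at most $n$ form a Serre subcategory $\mathcal N_n$, and $\mathcal N_0$ consists of the polynomial ones. We also consider a category $\mathcal G_n$ of polynomial functors on pairs $(V,L)$, where $V^*/L$ is finite of length $n$. Summing over $L$ gives a functor $\omega_n$. Over a finite field, this construction is due to Djament [Dja07].

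**Theorem 3** (Theorem 5.6). *For every $n\ge0$, the functor $\omega_n$ induces an equivalence $\mathcal G_n\simeq\mathcal N_n/\mathcal N_{n-1}$.*

### The locally finite property and Krull dimension

A functor in $\mathcal N$ with values of finite length is a finite direct sum of functors each having a single characteristic $p\ge0$ (see Section 6). Write $T_p$ for the $p$-primary part of a finite module $T$, with $T_0=0$.

**Theorem 4** (Theorems 6.2 and 6.5). *Let $F\in\mathcal N$ be nonzero, with values of finite length and of characteristic $p$. Then*
$$\operatorname{Kdim}F=\max_{T\in\mathcal T(F)}\ell(T_p).$$
*Moreover, there are polynomials $P_T$ such that $\ell(F(R^m))=\sum_{T\in\mathcal T(F)}P_T(m)\,|T|^m$ for all $m\ge2\operatorname{rk}F$.*

**Corollary 5** (Corollary 6.3). *Let $K$ be a division ring of characteristic $p$. All finitely generated functors in $\mathcal F(R,K)$ with finite-dimensional values have finite length if and only if $R$ has no finite quotient of characteristic $p$.*

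This contains part (2) of [DTV23, Conjecture 11.11], proved for commutative $R$ in [DT24, Théorème 9]. For finite rings of order invertible in a field $K$, dimension functions were studied in [DG24].

**Corollary 6** (Corollary 6.4). *In $\mathcal F(\mathbb F_q,\mathbb F_q)$, the projective functor $\mathbb F_q[\operatorname{Hom}(\mathbb F_q^n,-)]$ has Krull dimension $n$. The $n$-th layer of the Krull filtration of this category is equivalent, through $\omega_n$, to the category of locally finite functors on pairs $(V,W)$ with $W\subset V$ of dimension $n$.*

The first assertion is the strong form of the artinian conjecture [Kuh00, Conjecture 6.8], recorded as open in [Gan26]. Over $\mathbb F_2$ it was known for $n\le3$, by Powell [Pow98a] and Djament [Dja09]. The second is [Dja07, Conjecture 12.2.1]. The closest general results are Powell's simplicity theorem [Pow98b] and its extension in [Dja06]. The latter embeds these Grassmannian categories, for $q=2$, in the layers of a filtration defined by Powell's functors $\tilde\nabla_n$.

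### Finitely generated projective resolutions

**Theorem 7** (Theorem 7.1). *Let $k$ be a commutative noetherian ring, and suppose that $R$ and $R\otimes_{\mathbb Z}k$ are left noetherian. Then every finitely generated functor in $\mathcal F(R,k)$ with finitely generated values has a resolution by finitely generated projectives.*

In [DT24], this is proved for $R$ commutative, when either $R$ is essentially of finite type or $k$ is a field. The remaining commutative case is asked at the end of §11.3 there.

### Complements

The source $\mathbf P(R)$ cannot be replaced by an arbitrary additive category in Theorem 1 [DT24, §11.1]. For commutative $R$ and field coefficients, [DT24, Théorèmes 13–15] give finer decompositions, without filtration. We do not extend those.

### Methods

We use no weight decompositions. Theorem 1 follows by replacing the rows of a matrix, one at a time, by rows from a fixed finite set. This reduces it to the theorem of Sam and Snowden on finite sets. A related replacement, using the characteristic algebra, serves in [DT24] to pass to a finitely generated subring.

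The other results come from the action of the commutative group ring $\mathbb Z[\operatorname{Hom}(V,X)]$ on $F(V\oplus X)$. This action is already used in [DTV23]. We study its annihilators as functors of $X$, using the classical elimination of terms from a functional equation by difference operators. The resulting filtration is analogous to the rank stratification of [SS19].

### Organization

Section 1 fixes notation, and Section 2 proves Theorem 1. Section 3 introduces the profile. Section 4 proves Theorem 2 and is needed afterwards only in Section 7. Sections 5, 6 and 7 prove Theorems 3, 4 and 7.

## 1. Conventions, notation and recollections

**Convention.** The letters $U,V,W,X$ denote objects of $\mathbf P(R)$. Unless stated otherwise, functors go from $\mathbf P(R)$ to $\mathcal E$. A module is *finite* if its underlying set is finite, and a submodule is *cofinite* if the quotient is finite. Length is denoted by $\ell$.

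The dual $V^*$ is a left module, and $\operatorname{Hom}(V,X)=X\otimes_RV^*$ is additively generated by the maps $xl$, with $x\in X$ and $l\in V^*$. For $Y\in\mathcal E$ and a set $E$, we write $Y[E]$ for the sum of copies of $Y$ indexed by $E$. We extend a functor $F$ linearly to $\mathbb Z[\operatorname{Hom}(V,X)]$. The subfunctor generated by $Y\subset F(V)$ is denoted $\langle Y\rangle$. A finitely generated functor equals $\langle F(V)\rangle$ for some $V$.

### Polynomial functors

A functor $F$ is *polynomial of degree at most $j$* if it vanishes on the $(j+1)$-st power of the augmentation ideal of every $\mathbb Z[\operatorname{Hom}(V,X)]$. Equivalently, its $(j+1)$-st cross effect vanishes [EML54]. By the cross-effect decomposition, such a functor is generated by $F(R^j)$. If its values have finite length, then $m\mapsto\ell(F(R^m))$ is a polynomial function.

### Krull dimension

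Put $\operatorname{Kdim}0=-1$. An object has $\operatorname{Kdim}\le r$ if, in every descending chain of subobjects, all but finitely many successive quotients have $\operatorname{Kdim}\le r-1$. The dimension of an extension is the maximum of the dimensions of its two terms. In a locally noetherian category, a noetherian object has $\operatorname{Kdim}\le r$ exactly when it lies in the term $\mathcal K_r$ of Gabriel's Krull filtration [GR74].

### Functors on finite sets

**Theorem 1.1** (Sam–Snowden [SS17, §8]; see [Kra15, §7]). *Let $\Sigma$ be a finite set and $Y$ a noetherian object of $\mathcal E$. The contravariant functor $S\mapsto Y[\Sigma^S]$ on finite sets is noetherian.*

The reference [Kra15] assumes the target locally noetherian. One applies it to the subcategory of locally noetherian objects of $\mathcal E$, which is closed under subobjects.

## 2. The noetherian property

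If $F(V\oplus R)$ is noetherian, then there is a finite set $\Sigma\subset V^*$ such that
$$F\tbinom1r F(V)\subset\sum_{s\in\Sigma}F\tbinom1s F(V)\qquad\text{for all }r\in V^*.\tag{1}$$
Indeed, the sum over all $r$ of the left-hand sides equals a finite subsum.

**Theorem 2.1.** *Suppose that $F=\langle F(V)\rangle$ and that $F(V\oplus R)$ is noetherian. Then the contravariant functor $S\mapsto F(R^S)$ on finite sets is noetherian. Consequently $F$ and all its values are noetherian.*

*Proof.* The object $Y=F(V)$ is a retract of $F(V\oplus R)$, hence noetherian. Given $f:V\to X$ and $x\in X$, apply $F$ of the map $(f,x):V\oplus R\to X$ to (1). This gives
$$F(f+xr)Y\subset\sum_{s\in\Sigma}F(f+xs)Y .$$
A map $V\to R^S$ is a family of rows in $V^*$ indexed by $S$. The inclusion above allows us to replace any one row by elements of $\Sigma$ without changing the other rows. Doing this for each row in turn, we obtain
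$$F(R^S)=\sum_{w\in\Sigma^S}F(w)Y .$$
So $S\mapsto F(R^S)$ is a quotient of $S\mapsto Y[\Sigma^S]$, and Theorem 1.1 applies. The values of $F$ are quotients of finite sums of copies of $Y$. Finally, the lattice of subfunctors of $F$ embeds in that of $S\mapsto F(R^S)$. ∎

In particular, $\mathcal N$ is closed under subquotients and extensions.

**Example 2.2.** It is not enough for $F(V)$ to be noetherian. Let $R$ be a commutative local ring which is not noetherian, and let $K$ be a field. Let $F(X)$ have as $K$-basis the unimodular vectors of $X$ modulo $R^\times$, non-unimodular vectors being identified with $0$. Then $F$ is generated by $F(R)=K$. Reduction modulo a proper ideal $\mathfrak b$ has as kernel a subfunctor which contains $[1:b]-[1:0]$ exactly when $b\in\mathfrak b$. Hence $F$ is not noetherian.

## 3. Annihilators and the profile of a functor

### 3.1. Ideals

For a left module $T$, let $\Lambda_T(X)=\mathbb Z[X\otimes_RT]$ be the group ring of the additive group $X\otimes_RT$. An *ideal* of $\Lambda_T$ is a subfunctor whose values are ideals. Sums and products are formed valuewise. For a submodule $L\subset T$, put
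$$I_L=\ker(\Lambda_T\to\Lambda_{T/L}).$$
The ideal $I_L(X)$ is generated by the elements $[xl]-1$ with $x\in X$ and $l\in L$. Thus $I_{L+L'}=I_L+I_{L'}$.

The ring $\Lambda_{V^*}(X)=\mathbb Z[\operatorname{Hom}(V,X)]$ acts on $\tau_VF(X):=F(V\oplus X)$, naturally in $X$, with $[u]$ acting by $F\left(\begin{smallmatrix}1&0\\u&1\end{smallmatrix}\right)$. A subobject $Y\subset F(V)$ defines a constant subfunctor of $\tau_VF$, and $[u]\cdot Y=F\binom1uY$. An ideal $\mathfrak A$ of $\Lambda_{V^*}$ therefore gives a submodule $\mathfrak A\cdot Y\subset\tau_VF$. It also gives a subfunctor of $F$:
$$\mathfrak A\langle Y\rangle(X)=\sum_{\xi\in\mathfrak A(X)}F(\xi)Y.$$
The projection $\tau_VF\to F$ maps $\mathfrak A\cdot Y$ onto $\mathfrak A\langle Y\rangle$. Conversely $\mathfrak A\cdot Y\subset\tau_V(\mathfrak A\langle Y\rangle)$, because $\mathfrak A(V\oplus X)$ is an ideal containing $\mathfrak A(X)$. So the two functors vanish together. In that case we say that $\mathfrak A$ *kills* $Y$.

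Suppose $F\in\mathcal N$. The functor $\Lambda_{V^*}\cdot Y$ is generated by $[\mathrm{id}_V]\cdot Y$ and has noetherian values. It therefore belongs to $\mathcal N$, as do all its subfunctors.

For $v:V\to W$ and $L\subset V^*$, put $v_*L=\{l\in W^*: lv\in L\}$. Then $W^*/v_*L$ embeds in $V^*/L$.

**Lemma 3.1.** *Let $Y\subset F(V)$.*

1. *If $\prod_iI_{L_i}$ and $\prod_jI_{L'_j}$ kill $Y$, then so does $\prod_{i,j}I_{L_i+L'_j}$.*
2. *If $\prod_iI_{L_i}$ kills $Y$, then $\prod_iI_{v_*L_i}$ kills $F(v)Y$.*

*Proof.* Expand $\prod_{i,j}(I_{L_i}+I_{L'_j})$. Each term involves all the $I_{L_i}$ or all the $I_{L'_j}$, which proves (1). For (2), precomposition with $v$ is a ring homomorphism $\Lambda_{W^*}\to\Lambda_{V^*}$ sending $I_{v_*L}$ into $I_L$. ∎

**Theorem 3.2.** *Let $F\in\mathcal N$. For every $V$, there are a cofinite submodule $L\subset V^*$ and an integer $m$ such that $I_L^m$ kills $F(V)$.*

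*Proof.* Put $Y=F(V)$ and choose $\Sigma$ as in (1). We first show that
$$\prod_{s\in\Sigma}I_{R(r-s)}\ \text{ kills }Y\qquad\text{for every }r\in V^*.\tag{2}$$
By (1), there are an epimorphism $y:Z\to Y$ and maps $y_s:Z\to Y$ with $F\binom1ry=\sum_sF\binom1sy_s$. Apply $F(1\oplus x)$ for $x\in X$. In the $\Lambda_{V^*}(X)$-module $\mathcal E(Z,F(V\oplus X))$, we get
$$[xr]\,y=\sum_s[xs]\,y_s .$$
Now take elements $x_t\in X$ indexed by $t\in\Sigma$. For $J\subset\Sigma$, use this identity with $x=\sum_{t\in J}x_t$, and multiply it by $\prod_{t\notin J}(-[x_tt])$. Summing over $J$ yields
$$\prod_{t}\big([x_tr]-[x_tt]\big)\,y=\sum_s\prod_t\big([x_ts]-[x_tt]\big)\,y_s=0,$$
since the factor with $t=s$ vanishes. As $[x_tr]-[x_tt]$ is a unit times $[x_t(r-t)]-1$, this proves (2).

Let $N=\Lambda_{V^*}\cdot Y$, which is noetherian, and suppose that the theorem fails. Choose a submodule $N'\subset N$ maximal among those containing no $I_L^mN$ with $L$ cofinite.

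Fix $r\in V^*$, and suppose that $I_{R(r-s)}N\not\subset N'$ for every $s\in\Sigma$. By maximality, there are a cofinite $L$ and an $m$ with $I_L^mN\subset N'+I_{R(r-s)}N$ for all $s$. Applying these inclusions successively and using (2), we get $I_L^{m|\Sigma|}N\subset N'$. This is impossible.

Hence the submodule $L_0=\{l\in V^*:I_{Rl}N\subset N'\}$ satisfies $V^*=\Sigma+L_0$, so it is cofinite. But $I_{L_0}N\subset N'$, a contradiction. ∎

### 3.2. The profile

A *family* is a class $\mathcal T$ of finite left modules closed under isomorphisms and subquotients. A *$\mathcal T$-product* is a finite product of ideals $I_{L_i}\subset\Lambda_{V^*}$ with all $V^*/L_i\in\mathcal T$. The empty product is the unit ideal.

Call $\mathcal T$ *admissible* for $F\in\mathcal N$ if every $F(W)$ is killed by a $\mathcal T$-product. If $F=\langle Y\rangle$, it suffices that $Y$ be killed by one. This follows from Lemma 3.1(2), since $F(W)$ is a finite sum of objects $F(v)Y$. By Theorem 3.2, there is thus an admissible family with finitely many isomorphism classes. By Lemma 3.1(1), the intersection of two admissible families is admissible. This justifies the following definition.

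**Definition 3.3.** The *profile* $\mathcal T(F)$ is the smallest admissible family. For $p$ prime or zero, put
$$\operatorname{rk}F=\max_{T\in\mathcal T(F)}\ell(T),\qquad \operatorname{rk}_pF=\max_{T\in\mathcal T(F)}\ell(T_p).$$
The profile is empty exactly when $F=0$, and both ranks are then $-1$. Let $\mathcal N_n\subset\mathcal N$ consist of the functors of rank at most $n$.

The next lemma compares the profile, which is defined through functoriality, with annihilators of modules.

**Lemma 3.4.** *Let $F\in\mathcal N$.*

1. *Every finitely generated subfunctor $M\subset\tau_VF$ is annihilated by a $\mathcal T(F)$-product in $\Lambda_{V^*}$.*
2. *If a subfunctor $M\subset\Lambda_{V^*}\cdot F(V)$ is annihilated by a $\mathcal T$-product in $\Lambda_{V^*}$, then $\mathcal T(M)\subset\mathcal T$.*

*Proof.* The ring $\Lambda_{V^*\oplus W^*}(X)$ acts on $F(V\oplus W\oplus X)$. Its subring $\Lambda_{V^*}(X)$ acts through the module structure of $\tau_VF(W\oplus X)$. Its subring $\Lambda_{W^*}(X)$ acts through the module structure of $\tau_W(\tau_VF)(X)$.

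(1) Let $M$ be generated by $M(W)\subset F(V\oplus W)$. This object is killed by a $\mathcal T(F)$-product $\prod I_{L_i}$ with $L_i\subset V^*\oplus W^*$. Then $\mathfrak B=\prod I_{L_i\cap V^*}$ is a $\mathcal T(F)$-product in $\Lambda_{V^*}$, and $\mathfrak B(X)$ annihilates $M(W)$ inside $\tau_VF(W\oplus X)$. Apply the maps $(u,1):W\oplus X\to X$. We find that $\mathfrak B(X)$ annihilates every $M(u)M(W)$, hence all of $M(X)$.

(2) Let $\prod I_{L_i}$ be the given product, and fix $W$. Since $F(V\oplus W)$ is noetherian, there is a finite set $\Omega\subset\operatorname{Hom}(V,W)$ with
$$M(W)\subset\sum_{w\in\Omega}F\tbinom1wF(V).$$
Put $\Gamma_w=\{(a,b)\in V^*\oplus W^*:a+bw=0\}$. The ideal $I_{\Gamma_w}$ kills the term indexed by $w$, by Lemma 3.1(2) with $L=0$. So $M(W)\subset F(V\oplus W)$ is killed both by $\prod_wI_{\Gamma_w}$ and by $\prod_iI_{L_i}$. By Lemma 3.1(1), it is killed by $\prod_{i,w}I_{L_i+\Gamma_w}$.

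Now $(V^*\oplus W^*)/(L_i+\Gamma_w)\cong V^*/L_i$. Restricting to $\Lambda_{W^*}$, we see that the $\mathcal T$-product $\prod_{i,w}I_{(L_i+\Gamma_w)\cap W^*}$ kills $M(W)$ in the functor $M$. ∎

**Proposition 3.5.** *For $F'\subset F$ in $\mathcal N$, we have $\mathcal T(F)=\mathcal T(F')\cup\mathcal T(F/F')$. In particular, $\mathcal N_n$ is a Serre subcategory of $\mathcal N$.*

*Proof.* The inclusion $\supset$ is clear. Let $\mathfrak A$ be a $\mathcal T(F/F')$-product killing $(F/F')(V)$. Then $\mathfrak A\cdot F(V)$ is a finitely generated subfunctor of $\tau_VF'$. By Lemma 3.4(1), it is annihilated by a $\mathcal T(F')$-product $\mathfrak B$. So $\mathfrak B\mathfrak A$ kills $F(V)$. ∎

## 4. Decompositions of type $FP$

**Convention.** In this section, $\mathfrak a$ is a cofinite two-sided ideal of $R$, and a bar denotes reduction modulo $\mathfrak a$.

Say that $F$ has *degree at most $m$ along $\mathfrak a$* if $I_{\mathfrak aV^*}^{m+1}$ kills $F(V)$ for all $V$.

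**Proposition 4.1.** *Every $F\in\mathcal N$ has finite degree along some $\mathfrak a$. If $R$ has no nonzero finite quotient, then $F$ is polynomial.*

*Proof.* Write $F=\langle F(V)\rangle$ and take $L$ as in Theorem 3.2. Let $\mathfrak a$ be the annihilator of $V^*/L$. Then $\mathfrak aW^*\subset v_*L$ for every $v:V\to W$, and Lemma 3.1(2) gives the first assertion. The second is the case $\mathfrak a=R$. ∎

**Theorem 4.2.** *If $F$ has degree at most $m$ along $\mathfrak a$, then $F$ has a finite filtration with subquotients $X\mapsto B(\bar X,X)$, where each $B:\mathbf P(\bar R)\times\mathbf P(R)\to\mathcal E$ has degree at most $m$ in its second variable.*

*Proof.* We argue by induction on $m$. If $m=0$, then $F$ factors through $\mathbf P(\bar R)$. Suppose $m>0$. For $f:U\to V$ and maps $a_1,\dots,a_m:U\to V$ with entries in $\mathfrak a$, put
$$\{f;a\}=F\Big([f]\prod_i([a_i]-1)\Big):F(U)\to F(V).$$
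This symbol depends on $f$ only through $\bar f$, and it is additive in each $a_i$. It satisfies $F(u)\{f;a\}=\{uf;ua\}$ and $\{f;a\}F(u)=\{fu;au\}$. Writing $b_J=\sum_{i\in J}b_i$ for $J\subset\{1,\dots,m\}$, we deduce
$$\begin{aligned}\{g;b\}\{f;a\}&=\sum_J(-1)^{m-|J|}\{gf;(g+b_J)a_1,\dots,(g+b_J)a_m\}\\&=\sum_{\sigma\in\mathfrak S_m}\{gf;b_{\sigma(1)}a_1,\dots,b_{\sigma(m)}a_m\}.\end{aligned}\tag{3}$$

Let $F_1\subset F$ be the sum of the images of all symbols. Let $F_2\subset F_1$ be the intersection of $F_1$ with the kernels of all symbols. These are subfunctors, and both $F/F_1$ and $F_2$ have degree at most $m-1$ along $\mathfrak a$. It remains to treat $F_1/F_2$.

For $(V_1,V_2)\in\mathbf P(\bar R)\times\mathbf P(R)$, put
$$C(V_1,V_2)=\bigoplus_{(U,\bar f,a)}F(U),\qquad D(V_1,V_2)=\prod_{(W,\bar g,b)}F(W).$$
Here $\bar f:\bar U\to V_1$ and $\bar g:V_1\to\bar W$ are arbitrary, while $a_i:U\to V_2$ and $b_i:V_2\to W$ have entries in $\mathfrak a$. Both $C$ and $D$ are bifunctors, through their index sets.

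The last expression in (3) defines a natural transformation $\theta:C\to D$. Let $B$ be its image. The components of $\theta\circ C(1,v)$ are polynomial of degree at most $m$ in $v$, so $B$ has degree at most $m$ in its second variable. By (3), $B(\bar X,X)\cong F_1(X)/F_2(X)$ naturally in $X$. ∎

Every object of $\mathbf P(\bar R)\times\mathbf P(R)$ is a retract of some $(\bar X,X)$. So if $F\in\mathcal N$, the bifunctors $B$ are noetherian and have noetherian values.

**Proposition 4.3.** *Suppose that $F$ has degree at most $m$ along $\mathfrak a$, and that $\nu=|\bar R|$ acts invertibly on $F$. Then $F(X)\cong B(\bar X,X)$ for a bifunctor $B$ of degree at most $m$ in its second variable, unique up to isomorphism.*

*Proof.* We use a Jordan decomposition, as in [DTV23, §4]. Put $A=\operatorname{Hom}(V,X)$ and $\mathbb Z'=\mathbb Z[1/\nu]$. Let $J\subset\mathbb Z'[A]$ be the augmentation ideal, and let $I$ be the kernel of $\mathbb Z'[A]\to\mathbb Z'[\bar A]$. We claim that
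$$\mathbb Z'[A]/I^{m+1}\longrightarrow\mathbb Z'[\bar A]\otimes\mathbb Z'[A]/J^{m+1},\qquad[a]\mapsto[\bar a]\otimes[a],$$
is an isomorphism.

The group $1+I/I^{m+1}$ is uniquely $\nu$-divisible and contains $[a]^\nu$. Let $u(a)$ be the $\nu$-th root of $[a]^\nu$ in this group, and put $t(a)=[a]u(a)^{-1}$. Both $u$ and $t$ are homomorphisms, and $t(a)$ depends only on $\bar a$. By uniqueness of unipotent $\nu$-th roots, our map sends $u(a)$ to $1\otimes[a]$. It therefore sends $t(a)$ to $[\bar a]\otimes1$. So $[\bar a]\otimes[a']\mapsto t(a)u(a')$ defines an inverse.

These isomorphisms are compatible with composition. Hence $F$ extends uniquely to a functor of the required degree on the full subcategory of pairs $(\bar X,X)$. It then extends to their retracts. ∎

Together with Proposition 4.1, these two statements prove Theorem 2.

## 5. Grassmannian functors and the rank filtration

**Convention.** Throughout this section, $n\ge0$ is fixed.

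### 5.1. The functor $\omega_n$

Let $\mathbf{Gr}_n$ be the category of pairs $(V,L)$, where $V^*/L$ is finite of length $n$. Its morphisms $(V,L)\to(V',L')$ are the maps $v:V\to V'$ with $v_*L=L'$. The isomorphism class of $V^*/L$ is the *type* of the pair. Morphisms preserve types.

For $G:\mathbf{Gr}_n\to\mathcal E$, put
$$\omega_nG(V)=\bigoplus_LG(V,L).$$
A map $v$ acts on $G(V,L)$ by $G(v)$ if $v_*L$ has colength $n$, and by zero otherwise. This defines a functor, because colength cannot increase under $v_*$.

Say that $G$ has *degree at most $j$* if, for every $(V,L)$, the functor $X\mapsto G(V\oplus X,L\oplus X^*)$ has degree at most $j$. Let $\mathcal G_n$ be the category of functors $G$ which have finite degree, have noetherian values, and vanish outside finitely many types.

**Lemma 5.1.** *The functor $G$ has degree at most $j$ if and only if, for every $(V,L)$, the ideal $I_L^{j+1}$ kills $G(V,L)\subset\omega_nG(V)$.*

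*Proof.* The ideal $I_L^{j+1}$ is generated, as a functor of ideals, by the elements $\xi=\prod_{i=0}^j([e_il_i]-1)$. Here $l_i\in L$, and $(e_i)$ is the basis of $X=R^{j+1}$. The object $\xi\cdot G(V,L)$ lies in $G(V\oplus X,L\oplus X^*)$. It is sent to zero when any coordinate of $X$ is deleted, so it lies in the $(j+1)$-st cross effect. This proves necessity. For sufficiency, apply the condition to $(V\oplus X,L\oplus X^*)$ and use $I_{X^*}\subset I_{L\oplus X^*}$. ∎

**Lemma 5.2.** *If $m\ge n$, every object $(R^m,L)$ of $\mathbf{Gr}_n$ is isomorphic to one of the form $(R^n\oplus X,L_0\oplus X^*)$. If $m\ge2n$, any two objects $(R^m,L)$ of the same type are isomorphic.*

*Proof.* A module of length $n$ is generated by at most $n$ members of any generating set. So $n$ of the dual basis vectors generate $(R^m)^*/L$, and elementary operations move the others into $L$. For the second assertion, let $\pi,\pi':(R^n)^*\to T$ be surjections. Elementary operations transform $(\pi,0)$ into $(\pi,\pi')$, and then into $(0,\pi')$. ∎

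**Proposition 5.3.** *Let $G\in\mathcal G_n$. Then $\omega_nG\in\mathcal N_n$, and its profile consists of the subquotients of the types on which $G$ is nonzero. If the values of $G$ have finite length, then so does $G$.*

*Proof.* Each $V$ carries only finitely many $L$ of a given type, so $\omega_nG$ has noetherian values. Suppose $G$ has degree at most $j$. By Lemma 5.2, $G$ and each of its subfunctors are generated by their values on the objects $(R^{n+j},L)$. This gives the finite generation of $\omega_nG$ and the last assertion.

Lemma 5.1 gives one inclusion for the profile. For the other, let $Y=G(V,L)\ne0$, and consider a product $\prod_{i=1}^sI_{L_i}$ with no $L_i$ contained in $L$. Choose $l_i\in L_i\setminus L$. The element $\prod_i([e_il_i]-1)$ is a signed sum of terms $[u]$, where the maps $u:V\to R^s$ are pairwise distinct modulo $R^s\otimes L$. The corresponding maps $\binom1u$ embed $Y$ in pairwise distinct summands of $\omega_nG(V\oplus R^s)$. So the product does not kill $Y$.

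Thus any product killing $Y$ has a factor $I_{L_i}$ with $L_i\subset L$. It follows that $V^*/L$ lies in the profile. ∎

### 5.2. Subobjects and quotients

**Proposition 5.4.** *Let $G\in\mathcal G_n$ and $F\subset\omega_nG$. There is a subfunctor $G'\subset G$ such that $F\subset\omega_nG'$ and $\omega_nG'/F\in\mathcal N_{n-1}$.*

*Proof.* Put $H=\omega_nG$, and let $G$ have degree at most $j$. Let $Y_{V,L}$ be the projection of $F(V)$ to $G(V,L)$, and let $G'$ be generated by all the $Y_{V,L}$. Then $F\subset\omega_nG'$. Being noetherian, $\omega_nG'$ is generated by finitely many $Y_{V,L}$.

Fix one of them. Put $\mathfrak A=\prod I_{L'}^{j+1}$, where $L'$ runs over the submodules $L'\ne L$ with $G(V,L')\ne0$. By Lemma 5.1, $\mathfrak A$ kills all summands of $H(V)$ other than $G(V,L)$. Hence, for $\xi\in\mathfrak A(X)$,
$$H(\xi)Y_{V,L}=H(\xi)F(V)\subset F(X).$$
The image of $Y_{V,L}$ in $H/F$ is therefore killed both by $\mathfrak A$ and by $I_L^{j+1}$. By Lemma 3.1(1), it is killed by a product of ideals $I_{L+L'}$. Each $L+L'$ has colength less than $n$. ∎

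**Proposition 5.5.** *Let $F=\langle Y\rangle\in\mathcal N$, where $Y\subset F(V)$ is killed by $I_L^m$ and $(V,L)\in\mathbf{Gr}_n$. In $\mathcal N_n/\mathcal N_{n-1}$, the functor $F$ is a quotient of $\omega_nG$ for some $G\in\mathcal G_n$.*

*Proof.* For $L'\subset X^*$, put
$$E(X,L')=\sum_{f_*L=L'}F(f)Y\subset F(X),\qquad E(X)=\bigoplus_{L'}E(X,L').$$
Only finitely many $L'$ contribute, since $X^*/L'$ must embed in $V^*/L$. Let $v$ act by $F(v):E(X,L')\to E(X',v_*L')$. Then $E$ is a functor generated by $Y\subset E(V,L)$, it has noetherian values, and it maps onto $F$.

By Lemma 3.1(2), $I_{L'}^m$ kills $E(X,L')$ in $F$. Consider an element $[g]\prod_i([x_il_i]-1)$ with all $l_i\in L'$. Every map in its expansion sends $L'$ to $g_*L'$, so all these maps take $E(X,L')$ to the same summand. Hence $I_{L'}^m$ also kills $E(X,L')$ in $E$.

The summands with $L'$ of colength less than $n$ thus form a subfunctor of rank less than $n$. The quotient is $\omega_nG$, where $G(X,L')=E(X,L')$. By Lemma 5.1, $G\in\mathcal G_n$. ∎

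### 5.3. The structure theorem

**Theorem 5.6.** *The functor $\omega_n$ induces an equivalence $\mathcal G_n\to\mathcal N_n/\mathcal N_{n-1}$.*

*Proof.* The induced functor is exact. By Proposition 5.3, it sends nonzero objects to nonzero objects, so it is faithful. By Proposition 5.4, every subobject of $\omega_nG$ in the quotient category comes from a subfunctor of $G$.

Apply this to the graph of a morphism $\omega_nG_1\to\omega_nG_2$ in the quotient category. We get a subfunctor of $G_1\oplus G_2$ which projects isomorphically to $G_1$, and so is the graph of a morphism. Hence the functor is full. Its essential image is closed under subquotients and finite sums.

Now let $F=\langle Y\rangle\in\mathcal N_n$, with $Y=F(V)$. We may assume that $F$ has rank $n$. Then $Y$ is killed by an ideal
$$\mathfrak C\prod_{L\in\mathcal L}I_L^m,$$
where $\mathcal L$ is a nonempty finite set of submodules of colength $n$, and $\mathfrak C$ is a product of ideals $I_{L'}$ with $L'$ of smaller colength. The module $N=\Lambda_{V^*}\cdot Y$ maps onto $F$. It lies in $\mathcal N_n$ by Lemma 3.4(2). Put
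$$M=\bigcap_{L\in\mathcal L}I_L^mN .$$
For each $L\in\mathcal L$, the ideal $\mathfrak C\prod_{L'\in\mathcal L\setminus\{L\}}I_{L'}^m$ annihilates $M$. Moreover,
$$\prod_{\{L,L'\}}I_{L+L'}^{2m}\ \subset\ \prod_{\{L,L'\}}(I_L^m+I_{L'}^m)\ \subset\ \sum_L\prod_{L'\ne L}I_{L'}^m ,$$
where $\{L,L'\}$ runs over the two-element subsets of $\mathcal L$. The second inclusion holds because a choice of one element from each pair omits at most one element of $\mathcal L$.

So $M$ is annihilated by a product of ideals attached to submodules of colength less than $n$. By Lemma 3.4(2), $M\in\mathcal N_{n-1}$.

Finally, $N/M$ embeds in $\bigoplus_LN/I_L^mN$. The functor $N/I_L^mN$ is generated by the image of $[\mathrm{id}_V]\cdot Y$. This image is killed by $I_L^m$, because $N(\xi)([\mathrm{id}_V]\cdot Y)=\xi\cdot Y$. By Proposition 5.5, each $N/I_L^mN$ lies in the essential image. Therefore so do $N$ and $F$. ∎

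**Remark 5.7.** In this proof, $F$ is identified with some $\omega_nG$ whose values are subquotients of finite sums of values of $F$.

## 6. Functors with values of finite length

**Convention.** In this section, the functors considered belong to $\mathcal N$ and have values of finite length.

Such a functor has *characteristic $p$*, for $p$ prime, if a power of $p$ annihilates it. It has *characteristic $0$* if every nonzero integer acts invertibly on it. Apply Fitting's lemma to multiplication by integers on a generating value. This shows that every such functor is a finite direct sum of functors of a single characteristic.

### 6.1. Dévissage

Let $G\in\mathcal G_n$ be simple. It is nonzero on a single type $T$. By Proposition 5.4, for every nonzero $F\subset\omega_nG$ the quotient $\omega_nG/F$ has rank less than $n$. By Propositions 3.5 and 5.3, $\mathcal T(F)$ then consists of the subquotients of $T$. In particular, $F$ has rank $n$.

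**Lemma 6.1.** *A functor of rank $n$ has a finite filtration in which each subquotient either has rank less than $n$, or is a nonzero subfunctor of some $\omega_nG$, with $G\in\mathcal G_n$ simple and with values of finite length.*

*Proof.* By Theorem 5.6, Remark 5.7 and Proposition 5.3, the functor has finite length in $\mathcal N_n/\mathcal N_{n-1}$. Its composition factors there have the form $\omega_nG$, with $G$ as stated. Lift a composition series to a filtration.

Each step $F$ is isomorphic to some $\omega_nG$ in the quotient category, and $\omega_nG$ has no nonzero subfunctor in $\mathcal N_{n-1}$. So the isomorphism is represented by a map $F'\to\omega_nG$, where $F'\subset F$, and where both $F/F'$ and the kernel lie in $\mathcal N_{n-1}$. Refine the filtration accordingly. ∎

### 6.2. Krull dimension

**Theorem 6.2.** *If $F$ has characteristic $p$, then $\operatorname{Kdim}F=\operatorname{rk}_pF$.*

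*Proof.* We argue by induction on $n=\operatorname{rk}F$, the case $F=0$ being trivial. Both invariants take the maximum over the terms of an extension. By Lemma 6.1, we may assume that $F$ is a nonzero subfunctor of $H=\omega_nG$, with $G$ simple of type $T$ and degree at most $j$. Put $r=\ell(T_p)=\operatorname{rk}_pF$.

The division ring $\operatorname{End}(G)$ contains the prime field $\mathbb F$ of characteristic $p$. We take all group rings with coefficients in $\mathbb F$.

Choose $Y=G(V,L)\ne0$ and identify $V^*/L$ with $T$. Then $H=\langle Y\rangle$. For a simple submodule $S\subset T$, let $L_S\subset V^*$ be its preimage. Put
$$\mathfrak P=\prod_{S\subset T_p}I_{L_S},\qquad\mathfrak Q=\prod_{S\not\subset T_p}I_{L_S}^{j+1},\qquad H_i=\mathfrak P^i\mathfrak Q\langle Y\rangle .$$
Each $H_i$ is nonzero, by the proof of Proposition 5.3.

*Step 1: every nonzero subfunctor $H'\subset H$ contains some $H_i$.*

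The quotient $H/H'$ has rank less than $n$. By Lemmas 3.1(1) and 5.1, the image of $Y$ in it is killed by a product of ideals $I_{L'}$ with $L'\supsetneq L$. Each such $L'$ contains some $L_S$. So this image is killed by $(\prod_SI_{L_S})^i$ for large $i$.

If $S\not\subset T_p$, the augmentation ideal of $\mathbb F[X\otimes S]$ is idempotent. Hence $I_{L_S}\subset I_{L_S}^i+I_L$, and so $I_{L_S}^{j+1}\subset I_{L_S}^i+I_L^{j+1}$. It follows that $\mathfrak P^i\mathfrak Q$ kills the image of $Y$.

*Step 2: the upper bound.*

Let $\bar Y$ be the image of $Y$ in $H/H_i$. The functor $H_0/H_i$ is a quotient of $\mathfrak Q\cdot\bar Y$, which is annihilated by $\mathfrak P^i$. By Lemma 3.4(2), its profile consists of subquotients of the modules $T/S$ with $S\subset T_p$. So it has rank less than $n$, and $\operatorname{rk}_p\le r-1$. By induction, $\operatorname{Kdim}(H_0/H_i)\le r-1$.

By Step 1, all proper quotients of $H_0$ have dimension at most $r-1$. Thus $\operatorname{Kdim}H_0\le r$. The quotient $H/H_0$ has rank less than $n$, and $\operatorname{rk}_p\le r$, so its dimension is also at most $r$. Hence $\operatorname{Kdim}F\le r$. This finishes the proof if $r=0$.

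*Step 3: the lower bound.*

Suppose $r\ge1$, and fix a simple $S_0\subset T_p$. We shall find, for each $i$, an $i'>i$ with
$$\operatorname{rk}_p(H_i/H_{i'})\ge r-1.\tag{4}$$
By induction, this gives inside each $H_i$ an infinite descending chain whose successive quotients have dimension at least $r-1$. Step 1 then gives $\operatorname{Kdim}F\ge r$.

Let a bar denote the map $\Lambda_{V^*}\to\Lambda_T$. We define a morphism
$$\varphi:H(V\oplus X)\to\mathbb F[X\otimes T]\otimes Y.$$
The submodules $L'\subset(V\oplus X)^*$ of colength $n$ with $L'\cap V^*=L$ are the $\binom1z_*L$, for $z:V\to X$. They are parametrized by $\bar z\in X\otimes T$. On the corresponding summand, let $\varphi$ be $[\bar z]\otimes G(\mathrm{pr}_V)$. On all other summands, let it be zero. For $g\in\operatorname{End}(V)$, we then have
$$\varphi\circ H\tbinom gz\big|_Y=\begin{cases}[\bar g^{-1}\bar z]\otimes G(g)&\text{if }g_*L=L,\\0&\text{otherwise,}\end{cases}\tag{5}$$
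where $\bar g$ is the automorphism of $T$ induced by $l\mapsto lg$.

For $S\subset T_p$, the augmentation ideal of $\mathbb F[V\otimes S]$ is nilpotent. Choose $c$ such that $I_{L_S}(V)^c\subset I_L(V)^{j+1}$ for all these $S$, and put $i'=i+c+1$. We have $\Lambda_{V^*}(V\oplus X)=\Lambda_{V^*}(V)\otimes\Lambda_{V^*}(X)$, and $I_{L_S}(V\oplus X)$ is generated by $I_{L_S}(V)$ and $I_{L_S}(X)$. Hence
$$\mathfrak P(V\oplus X)^{i'}\subset I_L(V\oplus X)^{j+1}+\Lambda_{V^*}(V)\otimes\mathfrak P(X)^{i+1}.$$
The first term kills $Y$. The ideal $\bar{\mathfrak P}=\prod_{S\subset T_p}I_S$ is invariant under $\operatorname{Aut}(T)$. So (5) gives
$$\varphi\big(H_{i'}(V\oplus X)\big)\subset I_{S_0}(X)^{i+1}\otimes Y.\tag{6}$$

Suppose that (4) fails. Apply Lemma 3.4(1) to the image of $\mathfrak P^i\mathfrak Q\cdot Y$ in $\tau_V(H_i/H_{i'})$. We obtain a possibly empty product $\mathfrak B=\prod I_{L_h}$, with $\ell((V^*/L_h)_p)\le r-2$, such that
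$$\mathfrak B\mathfrak P^i\mathfrak Q\cdot Y\subset\tau_VH_{i'}.$$
No $L_h$ is contained in $L_{S_0}$, since $\ell((T/S_0)_p)=r-1$. By (6), and by (5) with $g=1$,
$$\bar{\mathfrak B}\,\bar{\mathfrak P}^i\,\bar{\mathfrak Q}\subset I_{S_0}^{i+1}.$$
The left side is a product $I_{T_1}\cdots I_{T_s}$ of ideals of $\Lambda_T$. Exactly $i$ of the $T_h$ equal $S_0$, and the others are not contained in $S_0$. Choose nonzero $t_h\in T_h$, outside $S_0$ whenever $T_h\ne S_0$. The product contains
$$\beta=([t_1]-1)\otimes\dots\otimes([t_s]-1)\in\mathbb F[T]^{\otimes s}=\Lambda_T(R^s).$$
The $I_{S_0}$-adic filtration of this ring is the tensor product of the filtrations on its factors. In $\mathbb F[T]$, the element $[t]-1$ has order $0$ if $t\notin S_0$, and order exactly $1$ if $0\ne t\in S_0$. So $\beta$ has order exactly $i$. This contradiction proves (4). ∎

### 6.3. Applications

Let $T$ be a finite module of length $n$, and let $Y\ne0$ be an object of finite length. The functor $X\mapsto Y[X\otimes T]$ is generated by the copy of $Y$ indexed by a surjection $w:V^*\to T$, and this copy is killed by $I_{\ker w}$. Discarding the non-surjective maps $X^*\to T$ gives a nonzero quotient $\omega_nG$ of type $T$. The profile of this functor therefore consists of the subquotients of $T$. If $Y$ has characteristic $p$, we obtain
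$$\operatorname{Kdim}Y[-\otimes_RT]=\ell(T_p).\tag{7}$$

**Corollary 6.3.** *All functors of characteristic $p$ in $\mathcal N$ with values of finite length have finite length, provided that $R$ has no finite quotient of characteristic $p$. The converse holds if $\mathcal E$ has a simple object of characteristic $p$.*

*Proof.* If $T$ is finite and $T_p\ne0$, then $R$ acts on $T/pT\neq0$ through a finite quotient of characteristic $p$. So the hypothesis forces $\operatorname{rk}_pF\le0$. Such an $F$ is artinian by Theorem 6.2 and noetherian by Theorem 2.1. The converse follows from (7). ∎

**Corollary 6.4.** *In $\mathcal F(\mathbb F_q,\mathbb F_q)$, the functor $\mathbb F_q[\operatorname{Hom}(\mathbb F_q^n,-)]$ has Krull dimension $n$. Moreover, $\omega_n$ induces an equivalence between the locally finite objects of $\mathcal F_{\mathcal Gr,n}$ and $\mathcal K_n/\mathcal K_{n-1}$.*

Here $\mathcal F_{\mathcal Gr,n}$ is the category of [Dja07]. Its objects are the functors on pairs $(V,W)$, with $W\subset V$ of dimension $n$, where a morphism of pairs maps $W$ onto $W'$.

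*Proof.* The first assertion is (7). Taking $W=L^\perp$ identifies $\mathbf{Gr}_n$ with the category of these pairs. Objects of finite length in $\mathcal F_{\mathcal Gr,n}$ have finite-dimensional values and are polynomial [Dja07]. With Proposition 5.3, this shows that they form exactly $\mathcal G_n$.

The category $\mathcal F(\mathbb F_q,\mathbb F_q)$ is locally noetherian, with $\mathcal N$ as its subcategory of noetherian objects. Theorem 6.2 gives $\mathcal N\cap\mathcal K_n=\mathcal N_n$. Theorem 5.6 is therefore the desired equivalence on noetherian objects. It extends to the whole categories by filtered colimits. ∎

**Theorem 6.5.** *There are polynomials $P_T\in\mathbb Q[t]$, indexed by the isomorphism classes in $\mathcal T(F)$, such that*
$$\ell(F(R^m))=\sum_TP_T(m)\,|T|^m\qquad\text{for }m\ge2\operatorname{rk}F.$$

*Proof.* We argue by induction on the rank $n$. By Lemma 6.1 and the discussion preceding it, it suffices to treat $F=\omega_nG$ with $G$ simple of type $T$. By Möbius inversion in the lattice of submodules of $T$, the number of $L\subset(R^m)^*$ of type $T$ is
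$$|\operatorname{Aut}T|^{-1}\sum_{T'\subset T}\mu(T',T)\,|T'|^m .$$
For $m\ge2n$, Lemma 5.2 shows that the objects $G(R^m,L)$ all have the same length, and that this length is polynomial in $m$. ∎

## 7. Finitely generated projective resolutions

**Convention.** In this section, $k$ is a commutative noetherian ring, $\mathcal E=k\text{-}\mathbf{Mod}$, and $R_k=R\otimes_{\mathbb Z}k$.

A functor is $pf_n$ if it has a projective resolution which is finitely generated in degrees at most $n$. We use three standard facts [DT23, Proposition 1.5 and Corollary 1.6].

- The property $pf_n$ is stable under extensions.
- A quotient of a $pf_{n+1}$ functor by a $pf_n$ subfunctor is $pf_{n+1}$.
- If a nonnegative complex of finitely generated projectives has $pf_n$ homology in all positive degrees, then its $H_0$ is $pf_{n+1}$.

We also use the Breen–Deligne resolution [Sch19, Theorem 4.5]. Every abelian group $A$ has a resolution, functorial in $A$, whose terms are finite sums of groups $\mathbb Z[A^r]$.

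**Theorem 7.1.** *All functors in $\mathcal N$ are $pf_\infty$ if and only if this holds for the additive ones and for the functors $X\mapsto k[X/X\mathfrak a]$, with $\mathfrak a$ a cofinite two-sided ideal. This is the case if $R$ and $R_k$ are left noetherian.*

*Proof.* The condition is clearly necessary. Suppose it holds, and let $F=\langle F(V)\rangle\in\mathcal N$, with $V=R^d$. Let $Q(X)$ be the image of $k[\operatorname{Hom}(V,X)]$ in $\operatorname{Hom}_k(F(V),F(V\oplus X))$. It is the quotient of this group algebra by an ideal. We have $Q\in\mathcal N$, and $F$ is a quotient of a finite sum of copies of $Q$.

Choose $\mathfrak a$ as in Proposition 4.1. The ideal $I\subset Q$ generated by $I_{\mathfrak aV^*}$ is nilpotent. The classes of the elements $[a]-1$, for $a\in X\otimes\mathfrak aV^*$, span an additive subfunctor $A\subset I/I^2$, which lies in $\mathcal N$. Each $I^j/I^{j+1}$ is a quotient of
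$$E_j(X)=k[X/X\mathfrak a]^{\otimes d}\otimes A(X)^{\otimes j}.$$

Take the tensor product of finitely generated projective resolutions of the factors of $E_j$. It is a complex of finitely generated projectives with $H_0=E_j$, and it computes the derived tensor product over $k$.

We claim that its homology lies in $\mathcal N$. Restrict to finite sets along $S\mapsto R^S$. By Theorems 2.1 and 1.1, each factor then has a resolution by finite sums of functors $k[\Sigma^S]$. These functors have free values, are noetherian, and are closed under tensor products. So the restricted homology is noetherian, which proves the claim.

Now suppose that all of $\mathcal N$ is $pf_n$, which holds for $n=0$. Then each $E_j$ is $pf_{n+1}$. So are its quotients, hence $Q$, and hence $F$. This proves the criterion by induction.

Assume next that $R$ and $R_k$ are left noetherian. By the Dold–Kan correspondence, $R/\mathfrak a$ has a simplicial resolution $T_\bullet$ by free left modules of finite rank. Then $k[X\otimes_RT_\bullet]$ resolves $k[X/X\mathfrak a]$ by finitely generated projectives, as in [DT23, §7].

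An additive functor in $\mathcal N$ has the form $A_M(X)=X\otimes_RM$, with $M$ a finitely generated $R_k$-module. Tensoring the Breen–Deligne resolution of $X$ with $k$ gives a complex of finitely generated projectives. Its homology is $A_{R_k}$ in degree $0$ and $A_\Theta$ in degree $1$, where $\Theta=\operatorname{Tor}_1^{\mathbb Z}(R,k)$, and it vanishes in higher degrees.

The $R_k$-module $\Theta$ is finitely generated. Indeed, $R$ and $k$ have finite filtrations whose subquotients are finitely generated modules, each either $\mathbb Z$-torsion-free or killed by a prime. For two such subquotients $M'$ and $M''$, the module $\operatorname{Tor}_1^{\mathbb Z}(M',M'')$ is zero or naturally isomorphic to $M'\otimes_{\mathbb Z}M''$. The claim follows because $R_k$ is left noetherian.

Suppose that $A_M$ is $pf_n$ for every finitely generated $M$, which holds for $n=0$. The complex above shows that $A_{R_k}$ is $pf_{n+1}$. An exact sequence $0\to M'\to R_k^a\to M\to0$ then shows that every such $A_M$ is $pf_{n+1}$. By induction, all of them are $pf_\infty$. ∎
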